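\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theol}{Theorem}
\renewcommand{\thetheol}{\Alph{theol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fC}{\mathfrak C}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
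\newcommand{\la}{\lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\N}{\mathbf N}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\rF}{\mathrm F}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Outer automorphism groups]{Outer automorphism groups of finitely presented simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every countable group is known to be the outer automorphism group of a finitely generated simple group. We settle the realisation problem for finitely presented groups. A group is the outer automorphism group of a finitely presented group if and only if it is countable and recursively presented, and it is then the outer automorphism group of a finitely presented \emph{simple} group.

The proof starts from a phenomenon found by Brothier in wreath products over Thompson's group $V$: automorphisms respect the coordinates, and the diagonal ones are outer. We use it to prescribe the normaliser of a permutation group, and again to compute the automorphisms of an enlarged twisted Brin--Thompson group.
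\end{abstract}

\maketitle

\section*{Introduction}

This article determines which groups are outer automorphism groups of finitely presented groups. One restriction is evident. From a finite presentation of $G$ one can list the automorphisms of $G$, and also the products of them that are inner. Hence $\Out(G)$ has a recursively enumerable presentation on countably many generators. We prove that there is no other restriction, even when $G$ is required to be simple.

\subsection*{Earlier realisation theorems}

$\bullet$ If no finiteness condition is imposed, then every group is an outer automorphism group, by a theorem of Matumoto \cite{Mat89}. Droste, Giraudet and G\"obel showed that the realising group can be taken simple \cite{DGG01}.

$\bullet$ The finitely generated case is also understood. Every countable group is the outer automorphism group of a finitely generated group (Bumagin--Wise \cite{BW05}), and even of a finitely generated simple group (Obraztsov \cite{Obr96}, Minasyan \cite{Min09}). These proofs use small cancellation theory. Very recently, Bruce and Takeishi obtained realisations by finitely generated simple topological full groups \cite{BT26}.

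$\bullet$ Much less was known for finitely presented groups. Finite groups are realised by fundamental groups of closed hyperbolic manifolds \cite{Koj88,BL05}. Every finitely presented group embeds in a finitely presented group with no outer automorphisms \cite{MS71,BS23}. Logan used Rips' construction to produce finitely presented groups with pathological outer automorphism groups \cite{Log15}. For finitely presented simple groups there are computations in particular cases, such as Brin's theorem that $\Out(T)$ has order two for Thompson's group $T$ \cite{Bri96}. We know of no earlier result realising all finitely presented groups, even without asking for simplicity.

\subsection*{Construction of groups}

Our starting point is Brothier's analysis of the restricted wreath products $\oplus_{\Q_2}\Ga\rtimes V$, where Thompson's group $V$ permutes the dyadic rationals $\Q_2$ \cite{Bro20}. He proves that their automorphisms are \emph{spatial}: they permute the coordinate copies of $\Ga$. He deduces that they are built from symmetries of the index set, from cocycles, and from automorphisms of $\Ga$ applied in all coordinates at once.

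We exploit the last kind. A nontrivial automorphism of $\Ga$ acting diagonally is outer, even if it is inner in $\Ga$, because the base of the wreath product only contains finitely supported maps. We can therefore choose which diagonal automorphisms become inner. Given a permutation group $G$ on a set $Z$, we adjoin a group $N$ acting diagonally and form
$$W(\Ga,N,G)=\oplus_Z\Ga\rtimes(G\times N).$$
The diagonal automorphisms that remain come from the normaliser of $N$, and they now count modulo $N$. If $G$ is chosen so that the other two kinds of automorphisms disappear, then we have realised a prescribed quotient $\Norm(N)/N$. Finite presentability is required of $N$ but not of its normaliser. This is why the quotient need not be finitely generated.

To obtain a simple group we take for $\Ga$ the modular group acting on Cantor space $\fC$, take $N=\Aut(\Ga)$, and pass to the topological full group of $W(\Ga,N,G)$ on $\fC^Z$.

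\subsection*{Presentation of the main results}

\begin{theol}[Theorem \ref{th:main}]\label{theol:A}
The following conditions on a group $Q$ are equivalent.
\begin{enumerate}
\item $Q$ is countable and recursively presented.
\item $Q\simeq\Out(S)$ for a finitely presented group $S$.
\item $Q\simeq\Out(S)$ for a finitely presented infinite simple group $S$.
\end{enumerate}
\end{theol}

Thus every finitely presented group is the outer automorphism group of a finitely presented simple group, and so is the additive group of rational numbers. Taking $Q$ finitely presented with unsolvable word problem gives a finitely presented simple group for which no algorithm decides whether an automorphism is inner.

The simple groups come from the next theorem. Recall that a permutation group has \emph{type} (A) if it is finitely presented, its point stabilisers are finitely generated, and it has finitely many orbits on pairs.

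\begin{theol}[Theorem \ref{th:simple}]\label{theol:B}
Let $G\leq\Sym(Z)$ be a transitive permutation group of type \textup{(A)} on an infinite set. Assume that the stabiliser of a point $z$ has no finite orbit in $Z\setminus\{z\}$. Then $G$ embeds in a finitely presented simple group $S$ such that
$$\Out(S)\simeq\Norm_{\Sym(Z)}(G)/G.$$
\end{theol}

{\bf Comparison with the work of Bruce and Takeishi.}
The closest earlier result is \cite{BT26}, and the group of Theorem \ref{theol:B} has the same architecture as theirs. They take a restricted product of copies of a groupoid, permute the coordinates, adjoin a diagonal action to absorb the diagonal automorphisms, and conclude with cocycle superrigidity. Their index set is one of Obraztsov's groups, and the groups they obtain are shown to be finitely generated. Two things are new here: the proof that the full group is finitely presented, and the construction of index groups of type (A) with a prescribed normaliser. Our building block is also different. It lets us prove the required rigidity by a short direct argument.

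\subsection*{Further comments on the results and proofs}

The main obstacle to Theorem \ref{theol:A} is algorithmic. A finitely presented simple group has solvable word problem while $Q$ may not, so we cannot build $S$ from a group containing $Q$. Instead we write $Q=\Norm_\Ga(N)/N$, where $N$ is finitely presented and $\Ga$ embeds in a group of type (A). Rips' construction only yields a finitely generated $N$. We correct this in Proposition \ref{prop:kernel} by letting a fibre product act on a free product. This step needs the theorem of Bartholdi and Mikhailov that recursively presented groups embed in groups of type $\rF_3$ \cite{BM26}; see also \cite{OAI26}.

The second obstacle is that the normaliser of $N$ may grow when $\Ga$ is placed in a larger group. We remove the excess by applying the wreath product construction three times, inside a permutation group of Belk, Fournier-Facio, Hyde and Zaremsky \cite{BFHZ25}. We do not use the general Boone--Higman embedding theorem.

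Section \ref{sec:prelim} states the results that we quote. Section \ref{sec:wreath} computes normalisers of wreath products. Section \ref{sec:quotient} realises $Q$ as $\Norm_{\Sym(Z)}(G)/G$, and Section \ref{sec:full} proves Theorems \ref{theol:B} and \ref{theol:A}.

\section{Preliminaries}\label{sec:prelim}

Groups act on the left and $[a,b]=aba^{-1}b^{-1}$. The normaliser of $N$ in $E$ is written $\Norm_E(N)$. For a permutation group $G\leq\Sym(Z)$ we put
$$\wh G:=\Norm_{\Sym(Z)}(G).$$
``Almost all'' means all but finitely many, and a map is \emph{almost constant} if it is constant outside a finite set.

\subsection{Finiteness properties}

A countable group is \emph{recursively presented} if it has a presentation with generators $x_0,x_1,\dots$ and a recursively enumerable set of relators. A group has type $\rF_n$ if it has a classifying space with finite $n$-skeleton. Type $\rF_2$ means finitely presented.

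\begin{lemma}\label{lem:necessary}
If $G$ is finitely presented, then $\Out(G)$ is countable and recursively presented.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_k$ generate $G$. The words that are trivial in $G$ form a recursively enumerable set. Hence so do the pairs of $k$-tuples of words that define mutually inverse endomorphisms. This gives a computable list $\theta_0,\theta_1,\dots$ of all automorphisms, together with their inverses. A word in the $\theta_i$ is inner when there is a word $w$ such that it sends each $a_j$ to $wa_jw^{-1}$. This condition is again recursively enumerable.
\end{proof}

\begin{theorem}\label{th:finiteness}
The following statements hold.
\begin{enumerate}
\item \textup{(\cite{Hig61}, \cite[IV.3 and IV.7]{LS77})} A recursively presented group with generators $x_0,x_1,\dots$ embeds in a finitely presented group, in such a way that a word representing $x_i$ can be computed from $i$.
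\item \textup{(\cite[Theorem B]{BM26})} Every recursively presented group embeds in a group of type $\rF_3$.
\item \textup{(\cite{Rip82})} For every finitely presented group $U$ there are a hyperbolic group $B$ and a surjection $\pi:B\to U$ with finitely generated kernel.
\item \textup{(\cite{BBMS00})} If in \textup{(3)} the group $U$ has type $\rF_3$, then the fibre product $\{(p_1,p_2)\in B\times B:\ \pi(p_1)=\pi(p_2)\}$ is finitely presented.
\item \textup{(\cite{Bro87}, \cite[Theorem 7.3.1]{Geo08})} Let a group act on an $(n-1)$-connected simplicial complex with finitely many orbits of simplices. Assume that the stabiliser of each $i$-simplex fixes it pointwise, and has type $\rF_{n-i}$ when $i<n$. Then the group has type $\rF_n$.
\end{enumerate}
\end{theorem}

\subsection{Permutation groups}

\begin{definition}
A permutation group $G\leq\Sym(Z)$ is \emph{admissible} if $Z$ is infinite, $G$ is transitive and of type (A), and $\Stab_G(z)$ has no finite orbit in $Z\setminus\{z\}$.
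\end{definition}

{\bf Wreath products.}
Cornulier proved that $\oplus_Z\Ga\rtimes G$ is finitely presented whenever $\Ga$ is finitely presented and $G\leq\Sym(Z)$ has type (A) \cite{Cor06}.

{\bf Groups of word maps.}
Let $\Si$ be a group and $F_n$ the free group on $t_1,\dots,t_n$. An element $u\in\Si*F_n$ can be evaluated at any $x\in\Si^n$, giving $u(x)\in\Si$. The group $\Si$ is \emph{mixed identity-free} if every $u\neq1$ has a nontrivial value. Each automorphism $\alpha$ of $\Si*F_n$ that fixes $\Si$ pointwise defines a permutation
$$x\mapsto\big(\alpha(t_1)(x),\dots,\alpha(t_n)(x)\big)$$
of $\Si^n$. We write $\cA_n(\Si)\leq\Sym(\Si^n)$ for the group of these permutations.

\begin{theorem}\label{th:typeA}
The following statements hold.
\begin{enumerate}
\item \textup{(\cite{BBMZ23})} Every hyperbolic group embeds in a permutation group of type \textup{(A)}.
\item \textup{(\cite[Theorem C]{BFHZ25})} Every permutation group of type \textup{(A)} embeds in a finitely presented, simple, mixed identity-free group.
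\item \textup{(\cite[Theorem E and Section 2]{BFHZ25})} If $\Si$ is finitely presented, simple and mixed identity-free and $n\geq2$, then $\cA_n(\Si)$ is $2$-transitive and of type \textup{(A)}. In particular, it is admissible.
\end{enumerate}
\end{theorem}

{\bf Thompson's group $T$.}
Let $\Q_2$ be the set of dyadic points of the circle $\R/\Z$. Thompson's group $T\leq\Sym(\Q_2)$ is finitely presented, simple and $2$-transitive, and it contains the dyadic rotations. The stabiliser of $0$ is the finitely generated group $F$ \cite{CFP96}. Let $T^\pm$ be generated by $T$ and the reflection $x\mapsto-x$. Every automorphism of $T$ is conjugation by an element of $T^\pm$ \cite{Bri96}.

\subsection{Groups acting on Cantor spaces}\label{sec:cantor}

{\bf The modular group.}
Consider the trivalent tree whose vertices are the nonempty binary words, where $u$ is joined to $u0$ and $u1$, and $0$ is joined to $1$. Its space of ends is $\fC=\{0,1\}^\N$. Order the neighbours of $u$ cyclically as $u0$, $u1$, and the remaining one. Let $\La$ be the group of tree automorphisms that preserve all these cyclic orders, and let $\La^\pm$ also contain those that reverse all of them. Then
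$$\La\simeq\Z/2\Z*\Z/3\Z\simeq\mathrm{PSL}_2(\Z),\qquad \La^\pm\simeq\mathrm{PGL}_2(\Z),$$
and $\La$ is simply transitive on oriented edges. We use the following standard facts.
\begin{enumerate}
\item[(M1)] Conjugation identifies $\La^\pm$ with $\Aut(\La)$.
\item[(M2)] The centraliser in $\La$ of a nontrivial element is cyclic of order $2$, $3$ or $\infty$. Hence $\La$ contains no direct product of two nontrivial groups. A nontrivial normal subgroup of $\La$ has trivial centraliser in $\La^\pm$.
\item[(M3)] An element $\la\in\La$ of infinite order has exactly two fixed points $\la^+,\la^-$ in $\fC$, and $\la^nx\to\la^+$ for all $x\neq\la^-$. Every nonempty open set contains both fixed points of such an element.
\item[(M4)] Only the identity of $\La^\pm$ fixes a nonempty open set pointwise. The germs of elements of $\La$ are exactly the germs of the prefix replacements $ux\mapsto vx$. Thus $\La$ and Thompson's group $V$ have the same germs.
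\end{enumerate}

{\bf Full groups.}
The \emph{topological full group} of a group $W$ of homeomorphisms of a Cantor space consists of the homeomorphisms that agree near each point with some element of $W$. For $G\leq\Sym(Z)$ with $Z$ countable, the \emph{twisted Brin--Thompson group} is the topological full group of $\oplus_ZV\rtimes G$ on $\fC^Z$. It is simple \cite{BZ22}, and it is finitely presented when $G$ has type (A) \cite{Zar24}.

{\bf Rubin's theorem.}
Let $S$ be a group of homeomorphisms of a Cantor space $Y$. Assume that for each nonempty clopen set $U$, the elements supported in $U$ act on $U$ with all orbits dense. Then every automorphism of $S$ is conjugation by a unique homeomorphism of $Y$ \cite{Rub89,BEM25}.

\section{General properties of extended wreath products}\label{sec:wreath}

In this section we construct new admissible groups from old ones while keeping exact control of their normalisers.

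\subsection{Extended wreath products}

Let $G\leq\Sym(Z)$ with $Z$ infinite, and let $M$ be a group. In the unrestricted wreath product $M^Z\rtimes G$ we have $(gfg^{-1})(z)=f(g^{-1}z)$. For $m\in M$ we write $\ov m$ for the constant map with value $m$, and $m_z$ for the map that has value $m$ at $z$ and is trivial elsewhere. The same notation applies to subgroups of $M$.

\begin{definition}
Given a normal subgroup $\Ga\lhd M$ and a subgroup $N\leq M$, the \emph{extended wreath product} is
$$W(\Ga,N,G):=\oplus_Z\Ga\rtimes(G\times\ov N)\leq M^Z\rtimes G.$$
\end{definition}

A map in $W(\Ga,N,G)\cap M^Z$ takes a single value almost everywhere, and this value lies in $N$. The map belongs to $\oplus_Z\Ga$ exactly when this value is trivial.

\begin{definition}
We say that $G$ has \emph{property} (E) if the following holds for every group $M$ and every $f\in M^Z$: if $z\mapsto f(gz)f(z)^{-1}$ is almost constant for each $g\in G$, then $f$ is almost constant.
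\end{definition}

When $f$ satisfies the hypothesis of this definition, we write $\chi_f(g)$ for the value of $f(gz)f(z)^{-1}$ at almost all $z$. The map $\chi_f:G\to M$ is a morphism, and it is trivial on elements that have infinitely many fixed points.

\begin{lemma}\label{lem:maps}
Assume that $G$ is transitive and has property \textup{(E)}. A map $f\in M^Z$ normalises $W:=W(\Ga,N,G)$ if and only if $f=k\ov m$ with $k\in\oplus_Z\Ga$ and $m\in\Norm_M(N)$.
\end{lemma}

\begin{proof}
Such products clearly normalise $W$. Conversely, assume that $f$ normalises $W$. For $g\in G$ the element $g^{-1}fgf^{-1}$ lies in $W\cap M^Z$, and it is the map $z\mapsto f(gz)f(z)^{-1}$. By property (E), $f$ takes some value $m$ almost everywhere. Then $g^{-1}fgf^{-1}$ is finitely supported, so all its values lie in $\Ga$. By transitivity all values of $f$ lie in $\Ga m$, that is $f\in(\oplus_Z\Ga)\ov m$. Hence $\ov m$ normalises $W\cap M^Z$. Looking at the values taken almost everywhere, we see that $m$ normalises $N$.
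\end{proof}

\subsection{A rigid index set}

Put $X:=\Q_2\times\Q_2$. Let $H\leq\Sym(X)$ be generated by $T^\pm\times T^\pm$ and the exchange of the two coordinates. The symbols $H$ and $X$ keep this meaning from now on.

\begin{lemma}\label{lem:H}
The group $H$ is admissible and primitive, satisfies $\wh H=H$, and has property \textup{(E)}.
\end{lemma}

\begin{proof}
The subgroup $T\times T$ has finite index in $H$ and has point stabiliser $F\times F$. There are three $H$-orbits of pairs, according to the number of coordinates in which the two points differ. Each of the two non-diagonal orbits is the edge set of a connected graph on $X$ of infinite valency. Hence $H$ is admissible and primitive.

Let $\theta\in\wh H$. It normalises $T\times T$, which is the smallest finite index subgroup of $H$, and it permutes the two simple factors. By Brin's theorem we may multiply $\theta$ by an element of $H$ so that it centralises $T\times T$. The stabiliser of $x\in X$ in $T\times T$ then fixes $\theta x$. Its only fixed point is $x$, so $\theta$ is the identity.

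Let $f$ satisfy the hypothesis of (E). The morphism $\chi_f$ is trivial on $F\times1$ and on $1\times F$, hence on $T\times T$ because $T$ is simple. So there is a finite set $I\subset\Q_2$ such that
$$f((t,1)x)=f(x)=f((1,t)x)$$
for all $x\notin I\times I$ and all $t$ in a finite symmetric generating set of $T$. It follows that $f$ is constant on each line $\Q_2\times\{b\}$ and $\{a\}\times\Q_2$ with $a,b\notin I$. Every line of the first kind meets every line of the second kind, and together they cover the complement of $I\times I$.
\end{proof}

\begin{remark}
The action of $V$ on $\Q_2$ does not have property (E): Brothier exhibits maps that normalise $\oplus_{\Q_2}\Ga\rtimes V$ without being almost constant \cite[Section 4.1]{Bro20}. This is one reason for replacing $V$ by $H$.
\end{remark}

\subsection{Normalisers}

Let $G\leq\Sym(Z)$ and $N\leq\wh G$. We regard $W(G,N,H)\leq\wh G^X\rtimes H$ as a permutation group on $Z\times X$, through
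$$f\cdot(z,x)=(f(x)z,x),\qquad h\cdot(z,x)=(z,hx).$$
The sets $Z\times\{x\}$ are called \emph{fibres}. The next statement is a permutation group counterpart of the description of automorphisms in \cite{Bro20}.

\begin{proposition}\label{prop:wreath}
Let $G$ be admissible and let $N\leq\wh G$ be finitely presented. Then $W:=W(G,N,H)$ is admissible and
$$\wh W=W(G,\Norm_{\wh G}(N),H).$$
In particular, $\wh W/W\simeq\Norm_{\wh G}(N)/N$.
\end{proposition}

\begin{proof}
The group $W_0:=\oplus_XG\rtimes H$ is finitely presented by Cornulier's theorem, and so is $W=W_0\rtimes N$. The group $W_0$ is transitive and has finitely many orbits on pairs. The stabiliser of $(z,x)$ in $W_0$ is
$$\big(\Stab_G(z)\times\oplus_{X\setminus\{x\}}G\big)\rtimes\Stab_H(x).$$
It is finitely generated since $\Stab_H(x)$ has finitely many orbits on $X$. Its only finite orbit is $\{(z,x)\}$. The stabiliser in $W$ contains it as a normal subgroup with quotient $N$. Thus $W$ is admissible.

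{\bf Claim:} Every $\theta\in\wh W$ permutes the fibres.

Consider a $W$-invariant equivalence relation that relates $(z,x)$ to $(z',x')$, where $x\neq x'$. The copy $G_x$ fixes $(z',x')$ and is transitive on $Z\times\{x\}$, so this fibre lies in a single class. By transitivity every fibre does. As $H$ is primitive, there is only one class. Hence the fibres form the coarsest $W$-invariant partition with more than one class, and the claim follows.

The permutation of $X$ induced by $\theta$ normalises $H$, so it belongs to $H$. After multiplying by an element of $H$ we may assume that $\theta\in\Sym(Z)^X$. The elements of $W$ supported in $Z\times\{x\}$ form the group $G_x$, which is therefore normalised by $\theta$. This means that $\theta\in\wh G^X$. We conclude by Lemma \ref{lem:maps}, applied to the permutation group $H$ and to $G\lhd\wh G$.
\end{proof}

The construction can be repeated, each time inside the previous normaliser.

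\begin{proposition}\label{prop:iterate}
Let $G$ be admissible and put $E_0:=\wh G$. For $1\leq i\leq n$, let $N_i$ be a finitely presented subgroup of $E_{i-1}$ and put $E_i:=\Norm_{E_{i-1}}(N_i)$. Then $G$ embeds in an admissible group $G_n$ such that $\wh G_n/G_n\simeq E_n/N_n$.
\end{proposition}

\begin{proof}
For $J\leq E_0$, let $J[i]:=J\times H^i$ act coordinatewise on $Z\times X^i$. We construct admissible groups $G_i\leq\Sym(Z\times X^i)$ such that $E_i[i]\leq\wh G_i$ and
\begin{equation}\label{eq:induction}
\Norm_{\wh G_i}(J[i])=\Norm_{E_i}(J)[i]\quad\text{for all }J\leq E_i.
\end{equation}
We start with $G_0:=G$. Given $G_{i-1}$, put $G_i:=W(G_{i-1},N_i[i-1],H)$. By Proposition \ref{prop:wreath} and the induction hypothesis, $G_i$ is admissible and
$$G_i=\oplus_XG_{i-1}\rtimes N_i[i],\qquad\wh G_i=\oplus_XG_{i-1}\rtimes E_i[i].$$
Hence $\wh G_i/G_i\simeq E_i/N_i$.

To check \eqref{eq:induction}, assume that $ke$ normalises $J[i]$, where $k\in\oplus_XG_{i-1}$ and $e\in E_i[i]$. Projecting to $E_i[i]$ shows that $e$ normalises $J[i]$, and then so does $k$. For $h$ in the last factor $H$ of $J[i]$, the commutator $[k,h]$ lies in $J[i]\cap\oplus_XG_{i-1}=\{1\}$. Thus $k$ is constant and finitely supported, hence trivial.
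\end{proof}

The last lemma of this section prepares an admissible group for Section \ref{sec:full}.

\begin{definition}
A permutation group $G$ has \emph{property} (C) if it has a finitely generated subgroup $A$ without finite orbits such that, for every finite union $\Omega$ of $A$-orbits, some $g\in G$ centralises $A$ and satisfies $g\Omega\cap\Omega=\emptyset$.
\end{definition}

\begin{lemma}\label{lem:plus}
If $G$ is admissible, then $G^+:=W(G,G,H)$ is admissible, has properties \textup{(E)} and \textup{(C)}, and satisfies $\wh{G^+}/G^+\simeq\wh G/G$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:wreath}, only (E) and (C) need a proof. For (C) take $A=T\times1\leq H$. A finite union of $A$-orbits lies in $Z\times\Q_2\times I$ with $I$ finite, and a small dyadic rotation in $1\times T$ moves this set off itself.

Let $f:Z\times X\to M$ satisfy the hypothesis of (E). Since $H$ has property (E), each map $f(z,\cdot)$ takes some value $f_0(z)$ almost everywhere. In particular, $\chi_f$ is trivial on $H$. As $H$ is finitely generated and transitive, $f(z,\cdot)$ is constant for almost all $z$. Hence $f(z,x)=f_0(z)$ for almost all pairs $(z,x)$.

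Fix $g\in G$ and $x\in X$. The element $g_x$ has infinitely many fixed points, so $\chi_f(g_x)=1$ and $f_0(gz)=f_0(z)$ for almost all $z$. On the other hand, since $X$ is infinite, $f_0(gz)=\chi_f(\ov g)f_0(z)$ for \emph{all} $z$. Comparing the two gives $\chi_f(\ov g)=1$. So $f_0$ is $G$-invariant, hence constant.
\end{proof}

\section{Description of recursively presented groups as normaliser quotients}\label{sec:quotient}

The goal of this section is to write any recursively presented group as $\wh G/G$ with $G$ admissible. We first obtain it as a normaliser quotient inside an abstract group, and then pass to permutation groups.

\subsection{From a presentation to a normaliser}

\begin{lemma}\label{lem:U}
Let $Q$ be countable and recursively presented. There are a group $U$ of type $\rF_3$ and a free subgroup $L\leq U$ of rank two such that $\Norm_U(L)/L\simeq Q$.
\end{lemma}

\begin{proof}
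Embed $Q$ in a finitely presented group $C$ as in Theorem \ref{th:finiteness}(1). The double $C*_QC$ is then recursively presented, so it embeds in a group $U_0$ of type $\rF_3$. Thus $U_0$ contains two finitely presented subgroups $C_1,C_2$ with $C_1\cap C_2\simeq Q$. Put
$$U:=\langle U_0,s_1,s_2\mid [s_1,C_1]=[s_2,C_2]=1\rangle,\qquad L:=\langle s_1,s_2\rangle.$$
Theorem \ref{th:finiteness}(5), applied to the Bass--Serre tree, shows that $U$ has type $\rF_3$. Killing $U_0$ shows that $L$ is free on $s_1,s_2$, and gives a retraction $r:U\to L$.

Let $v$ be the vertex with stabiliser $U_0$. The group $L$ acts freely on the tree, because $r$ kills all vertex stabilisers. The $L$-translates of the edges $[v,s_1v]$ and $[v,s_2v]$ form a copy of the Cayley tree of $L$, which is the unique minimal $L$-invariant subtree. It is preserved by $\Norm_U(L)$, and $L$ is transitive on its vertices. Hence $\Norm_U(L)=L\cdot(\Norm_U(L)\cap U_0)$.

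If $u\in U_0$ normalises $L$, then $ulu^{-1}=r(ulu^{-1})=l$ for all $l\in L$. By Britton's lemma, $u\in C_1\cap C_2$. Therefore $\Norm_U(L)=L\times(C_1\cap C_2)$.
\end{proof}

\subsection{A finitely presented kernel}

The group $U$ may have unsolvable word problem. We replace it by an extension.

\begin{proposition}\label{prop:kernel}
Let $U$ be a group of type $\rF_3$. There are a finitely presented group $\Ga$ and a surjective morphism $\psi:\Ga\to U$ such that:
\begin{enumerate}
\item the kernel of $\psi$ is finitely presented, and it is nontrivial if $U$ is;
\item $\Ga$ embeds in a permutation group of type \textup{(A)}.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\pi:B\to U$ as in Theorem \ref{th:finiteness}(3). Its kernel $R$ is finitely generated, and the fibre product $P\leq B\times B$ is finitely presented. Let $B_1,B_2$ be two copies of $B$, and write $b^{(i)}\in B_i$ for the copy of $b$. Define
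$$\Ga:=(B_1*B_2)\rtimes P,\qquad p\,b^{(i)}p^{-1}=(p_ibp_i^{-1})^{(i)}\quad\text{for }p=(p_1,p_2)\in P.$$
This group is finitely presented. The formulae $\psi(b^{(i)})=\pi(b)$ and $\psi(p)=\pi(p_1)=\pi(p_2)$ define a surjection $\psi:\Ga\to U$. Let $K$ be its kernel.

Proof of (1).
We have $\Ga=(B_1\rtimes P)*_P(B_2\rtimes P)$. Since $\psi(P)=U$, the group $K$ is transitive on the edges of the Bass--Serre tree. As $K\cap P=R\times R$, we get
\begin{equation}\label{eq:amalgam}
K=K_1*_{R\times R}K_2,\qquad K_i:=K\cap(B_i\rtimes P).
\end{equation}
For $p\in P$ put $j_i(p):=(p_i^{(i)})^{-1}p$. This element centralises $B_i$. It follows that $j_i$ is an injective morphism and that $B_i\rtimes P=B_i\times j_i(P)$. Moreover $j_i(P)\subset K$, so $K_i=R^{(i)}\times j_i(P)$. In particular, $K$ is nontrivial if $U$ is.

For $r\in R$ write $r':=(r,1)$ and $r'':=(1,r)$, which are elements of $P$. We have
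$$r'=r^{(1)}j_1(r')=j_2(r'),\qquad r''=r^{(2)}j_2(r'')=j_1(r'').$$
Hence $K_1=j_1(P)\rtimes(R\times1)$ and $K_2=j_2(P)\rtimes(1\times R)$, where the actions are
$$r'j_1(p)r'^{-1}=j_1(r'pr'^{-1}),\qquad r''j_2(p)r''^{-1}=j_2(r''pr''^{-1}).$$

Let $\widetilde K$ be the quotient of the free product of two copies $k_1(P),k_2(P)$ of $P$ by the relations
\begin{equation}\label{eq:relations}
\begin{aligned}
k_2(r')\,k_1(p)\,k_2(r')^{-1}&=k_1(r'pr'^{-1}),\\
k_1(r'')\,k_2(p)\,k_1(r'')^{-1}&=k_2(r''pr''^{-1}),
\end{aligned}
\end{equation}
where $r$ and $p$ run over finite generating sets of $R$ and $P$. The group $\widetilde K$ is finitely presented. For fixed $r$, both sides of each relation are morphisms in $p$, so the relations hold for all $p\in P$. The elements $r$ for which they hold for all $p$ form a subgroup, so they hold for all $r\in R$.

The assignment $k_i(p)\mapsto j_i(p)$ defines a morphism $\widetilde K\to K$. It is onto because $j_1(P)$ and $j_2(P)$ together generate $K_1$ and $K_2$. In the other direction, \eqref{eq:relations} provides morphisms
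\begin{align*}
K_1\to\widetilde K,&\quad j_1(p)r'\mapsto k_1(p)k_2(r'),\\
K_2\to\widetilde K,&\quad j_2(p)r''\mapsto k_2(p)k_1(r'').
\end{align*}
Both send $r'$ to $k_2(r')$ and $r''$ to $k_1(r'')$. By \eqref{eq:amalgam} they combine into a morphism $K\to\widetilde K$, and the composite $\widetilde K\to K\to\widetilde K$ is the identity. Hence $K\simeq\widetilde K$.

Proof of (2).
By Theorem \ref{th:typeA}, $B$ is a subgroup of a finitely presented, simple, mixed identity-free group $\Si$. The formulae
\begin{align*}
b^{(i)}\cdot(x,y_1,y_2)&=(y_iby_i^{-1}x,\ y_1,\ y_2),\\
p\cdot(x,y_1,y_2)&=(x,\ y_1p_1^{-1},\ y_2p_2^{-1})
\end{align*}
define a morphism $\Ga\to\cA_3(\Si)$. The last two coordinates show that its kernel lies in $B_1*B_2$. An element of $B_1*B_2$ multiplies $x$ by the value at $(y_1,y_2)$ of its image under
$$B_1*B_2\to\Si*F_2,\qquad b^{(i)}\mapsto t_ibt_i^{-1}.$$
This morphism is injective by the normal form in free products. As $\Si$ is mixed identity-free, $\Ga$ embeds in $\cA_3(\Si)$, which has type (A).
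\end{proof}

\subsection{From an abstract group to a permutation group}

The next two lemmas keep normalisers from growing when we pass from $\Ga$ to a permutation group. The first is in the spirit of the complete embeddings of \cite{MS71,BS23}.

\begin{lemma}\label{lem:free}
Let $\Si$ be an infinite finitely generated simple group and let $\Phi:=\Si*\langle t\rangle$, with $\langle t\rangle$ infinite cyclic. Let $\Ga\leq\Si$ be nontrivial and not isomorphic to $\Si$. There is a conjugate $\Si'$ of $\Si$ in $\Phi$ such that $\Ga^*:=\langle\Ga,\Si'\rangle$ is the free product $\Ga*\Si'$, and every automorphism of $\Phi$ mapping $\Ga^*$ onto itself is conjugation by an element of $\Ga^*$.
\end{lemma}

\begin{proof}
Let $\cT$ be the Bass--Serre tree of $\Phi$, seen as an HNN extension of $\Si$ over the trivial group. Its edge stabilisers are trivial. Its vertices correspond bijectively to the conjugates of $\Si$, and we write $v$ for the vertex fixed by $\Si$. By Kurosh's theorem these conjugates are the maximal infinite simple subgroups of $\Phi$, so automorphisms permute them. An automorphism preserving $\Si$ sends $t$ to $at^{\pm1}b$ for some $a,b\in\Si$; this is classical, see \cite[Sections 1 and 2]{BFHZ25}. It follows that $\Aut(\Phi)$ acts on $\cT$, extending the action of $\Phi$.

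Choose generators $a_1,\dots,a_n$ of $\Si$ with $a_1=1$, and put
$$w:=t\,a_1\,t\,a_2\cdots t\,a_n\,t,\qquad\Si':=w\Si w^{-1},\qquad I:=[v,wv].$$
The Bass--Serre tree of $\Ga*\Si'$ maps equivariantly to $\cT$, with its base edge stretched along $I$. This map is locally injective because edge stabilisers in $\cT$ are trivial, so it is injective. Hence $\Ga^*=\Ga*\Si'$, and the stabilisers of $v$ and $wv$ in $\Ga^*$ are $\Ga$ and $\Si'$.

A nontrivial element of $\Ga^*$ that fixes a vertex of $\cT$ also fixes its projection to the subtree $\Ga^*I$, and the two must coincide. So the vertices with nontrivial stabiliser in $\Ga^*$ are those of $\Ga^*v\cup\Ga^*wv$. The $\Ga^*$-translates of $I$ are exactly the segments that join two such vertices and contain no third one.

Let $\theta\in\Aut(\Phi)$ map $\Ga^*$ onto itself. By the above, $\theta$ sends $I$ to a $\Ga^*$-translate of $I$. After composing with conjugation by an element of $\Ga^*$, we may assume that $\theta I=I$. Since $\Ga\not\simeq\Si'$, both endpoints are fixed. Thus $\theta(\Si)=\Si$ and $\theta(w)\in w\Si$. Write $\theta(t)=at^\varepsilon b$. Comparing normal forms in $\theta(w)\in w\Si$ gives $\varepsilon=1$, $a=1$ and $b\theta(a_i)=a_i$ for all $i$. The case $i=1$ gives $b=1$, and so $\theta$ is the identity.
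\end{proof}

Now assume that $\Si$ is finitely presented, simple and mixed identity-free. For $u\in\Phi=\Si*\langle t\rangle$ and $a,b\in\Si$, consider the following elements of $\cA_2(\Si)$:
$$\la_u(x,y)=(u(y)x,y),\quad\rho_a(x,y)=(xa^{-1},y),\quad\mu_{a,b}(x,y)=(x,ayb^{-1}).$$
The maps $\la,\rho,\mu$ are injective morphisms; for $\la$ this is the absence of mixed identities. Their images generate the finitely presented group
$$D:=\big(\la(\Phi)\rtimes\mu(\Si^2)\big)\times\rho(\Si).$$

\begin{lemma}\label{lem:D}
Let $\theta\in\Sym(\Si^2)$ normalise $D$. Then $\theta$ normalises $\la(\Phi)$. If it centralises $\la(\Phi)$, then $\theta\in\rho(\Si)$.
\end{lemma}

\begin{proof}
The group $D$ contains all left and right translations of $\Si^2$. So a $D$-invariant partition is the coset partition of one of the four normal subgroups of $\Si^2$. The cosets of $1\times\Si$ are not permuted by $\la_t$. Hence the sets $\Si\times\{y\}$ form the only nontrivial $D$-invariant partition, and $\theta$ permutes them. It therefore normalises the kernel of the action of $D$ on these sets, which is $D_0:=\la(\Phi)\times\rho(\Si)$.

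By Kurosh's theorem, $\Phi$ has no normal subgroup isomorphic to $\Si$. So $\rho(\Si)$ is the only such normal subgroup of $D_0$. Its centraliser in $D_0$ is $\la(\Phi)$. Both are therefore normalised by $\theta$.

Assume that $\theta$ centralises $\la(\Phi)$. The fixed set of $\la_{y^{-1}t}$ is $\Si\times\{y\}$, so $\theta$ preserves each of these sets and commutes there with left translations. Hence $\theta(x,y)=(xf(y)^{-1},y)$ for some map $f:\Si\to\Si$. The element $\mu_{a,b}^{-1}\theta\mu_{a,b}\theta^{-1}$ lies in $D_0$ and centralises $\la(\Phi)$, so it lies in $\rho(\Si)$. This means that
$$\chi(a,b):=f(ayb^{-1})f(y)^{-1}$$
does not depend on $y$. Then $\chi:\Si^2\to\Si$ is a morphism, and taking $y=1$ shows that it kills the diagonal. The diagonal normally generates $\Si^2$, so $\chi$ is trivial and $f$ is constant.
\end{proof}

\begin{theorem}\label{th:permutation}
Let $Q$ be countable and recursively presented, and let $J$ be a permutation group of type \textup{(A)}. There is an admissible group $G$ that contains a copy of $J$ and satisfies $\wh G/G\simeq Q$.
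\end{theorem}

\begin{proof}
Take $L\leq U$ from Lemma \ref{lem:U} and $\psi:\Ga\to U$ from Proposition \ref{prop:kernel}. The group $N:=\psi^{-1}(L)$ is nontrivial, and it is finitely presented because $\ker\psi$ and $L$ are. Moreover,
$$\Norm_\Ga(N)/N\simeq\Norm_U(L)/L\simeq Q.$$
A product of two groups of type (A) has type (A) on the disjoint union of the two sets. By Theorem \ref{th:typeA}(2), $\Ga\times J$ thus embeds in a finitely presented, simple, mixed identity-free group $\Si$. The group $\Ga$ is not simple, so Lemma \ref{lem:free} provides a finitely presented subgroup $\Ga^*=\Ga*\Si'$ of $\Phi$.

We apply Proposition \ref{prop:iterate} to the admissible group $\cA_2(\Si)$, which contains $J$, with
$$N_1:=D,\qquad N_2:=\la(\Ga^*)\times\rho(\Si),\qquad N_3:=\la(N)\times\rho(\Si).$$
These groups are finitely presented, and $N_2\leq N_1\leq E_1$ and $N_3\leq N_2\leq E_2$.

Let $\theta\in E_2$. By Lemma \ref{lem:D} it normalises $\la(\Phi)$, hence also $\la(\Phi)\cap N_2=\la(\Ga^*)$. By Lemma \ref{lem:free} there is $\gamma\in\Ga^*$ such that $\la_\gamma^{-1}\theta$ centralises $\la(\Phi)$. By Lemma \ref{lem:D} again, $\la_\gamma^{-1}\theta\in\rho(\Si)$. This shows that $E_2=N_2$.

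A free factor is malnormal, so $\Norm_{\Ga^*}(N)=\Norm_\Ga(N)$. Therefore $E_3=\la(\Norm_\Ga(N))\times\rho(\Si)$ and $E_3/N_3\simeq Q$.
\end{proof}

\section{Description of the automorphism group of a full group}\label{sec:full}

Until Section \ref{sec:conclusion} we fix an admissible group $G\leq\Sym(Z)$ with properties (E) and (C). Let $Y$ be the Cantor space $\fC^Z$. The group $(\La^\pm)^Z\rtimes\Sym(Z)$ acts on it by
$$(fg\cdot y)(z)=f(z)\,y(g^{-1}z).$$
This action is \emph{topologically free}: only the identity fixes a nonempty open set pointwise. Indeed, such an element $fg$ has $g=1$, since distinct coordinates vary independently, and then $f=1$ by (M4). We put
$$W:=W(\La,\La^\pm,G)=\oplus_Z\La\rtimes(G\times\ov{\La^\pm})$$
and let $S$ be the topological full group of $W$ on $Y$.

\subsection{Simplicity and finite presentability}

A \emph{$W$-map} is a homeomorphism $s$ between two clopen subsets of $Y$ that agrees near each point $y$ with an element $s'(y)\in W$. By topological freeness, $s'(y)$ is unique and locally constant in $y$, and $(s_1s_2)'(y)=s_1'(s_2y)s_2'(y)$. The \emph{label} $\ell_s(y)\in\La^\pm$ is the image of $s'(y)$ under the projection $W\to\ov{\La^\pm}\simeq\La^\pm$.

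Let $S_0\leq S$ be the subgroup of elements whose label is everywhere trivial. By (M4) it is the twisted Brin--Thompson group of $G$. Hence $S_0$ is simple and finitely presented.

\begin{lemma}\label{lem:transitive}
Let $U,U'\subset Y$ be nonempty clopen sets and let $l\in\La^\pm$. There is a $W$-map from $U$ onto $U'$ with constant label $l$.
\end{lemma}

\begin{proof}
Call \emph{brick} a set obtained by prescribing a prefix for finitely many coordinates. Prefix replacements map any brick onto any other, with trivial label. A nonempty clopen set is a finite disjoint union of bricks, and a brick is a disjoint union of two bricks. So $U$ and $U'$ can be cut into the same number of bricks, which settles the case $l=1$. In general, compose $\ov l:Y\to Y$ with maps $U\to Y$ and $Y\to U'$ of trivial label.
\end{proof}

It follows that the elements of $S_0$ supported in a nonempty clopen set form a copy of $S_0$, and that Rubin's theorem applies to $S$.

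\begin{proposition}\label{prop:simple}
The group $S$ is simple.
\end{proposition}

\begin{proof}
Let $J\lhd S$ contain an element $s\neq1$, and choose a nonempty clopen set $U$ with $sU\cap U=\emptyset$. If $a,b\in S_0$ are supported in $U$, then $[a,b]=[[a,s],b]\in J$. Thus $J\cap S_0$ is nontrivial, and $S_0\subset J$.

For $l\in\La^\pm$ and any proper nonempty clopen set $U$, choose $s_{U,l}\in S$ supported in $U$ with label $l$ on $U$. Two choices differ by an element of $S_0$, and $S_0$ is transitive on such sets $U$. So the class of $s_{U,l}$ in $S/J$ depends only on $l$. Cutting $U$ in two shows that this class equals its square, hence is trivial. Finally, any $s\in S$ has constant labels $l_i$ on the pieces of a clopen partition $U_1,\dots,U_n$ with $n\geq2$, and then $s\in S_0\,s_{U_1,l_1}\cdots s_{U_n,l_n}\subset J$.
\end{proof}

The next proof follows Brown's method for Thompson's groups \cite{Bro87}, with a complex that only records labels.

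\begin{proposition}\label{prop:fp}
The group $S$ is finitely presented.
\end{proposition}

\begin{proof}
Consider the pairs $(\cP,u)$, where $\cP$ is a finite partition of $Y$ into nonempty clopen sets and $u:Y\to\La^\pm$ is locally constant. Identify $(\cP,u)$ with $(\cP,u')$ if $u^{-1}u'$ is constant on each piece of $\cP$. A class $[\cP,u]$ is called a \emph{vertex}, and its \emph{height} is $|\cP|$. We order the vertices by declaring $[\cP,u]\leq[\cP',u]$ whenever $\cP'$ refines $\cP$. The group $S$ preserves order and height under the action
$$s[\cP,u]=[s\cP,s\cdot u],\qquad(s\cdot u)(sy)=\ell_s(y)u(y).$$
We have $[\cP,u]\leq[\cP',1]$ for every sufficiently fine $\cP'$. So the poset is directed and its order complex $\cX$ is contractible. Let $\cX_n$ be the subcomplex spanned by the vertices of height at most $n$.

{\bf Claim 1:} There are finitely many orbits of simplices in $\cX_n$, and their stabilisers are finitely presented.

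Let $(U_1,\dots,U_m)$ and $(U_1',\dots,U_m')$ be ordered clopen partitions, and let $u,u'$ be locally constant. Cut $U_i$ and $U_i'$ into the same number of nonempty clopen sets on which $u$ and $u'$, respectively, are constant. Lemma \ref{lem:transitive} then gives $s\in S$ with $sU_i=U_i'$ and $s\cdot u=u'$. Hence each simplex can be moved to one of the form $[\cP_0,1]<\dots<[\cP_k,1]$, where $\cP_k$ is a partition fixed in advance for each height. In $\cX_n$ there are finitely many of these.

An element preserving each piece of $\cP_k$ stabilises this simplex exactly when its label is constant on each piece of $\cP_0$. Such elements form a finite index subgroup $J$ of the stabiliser. By Lemma \ref{lem:transitive}, reading the labels gives an exact sequence
$$1\to S_0^{\,|\cP_k|}\to J\to(\La^\pm)^{|\cP_0|}\to1.$$
So $J$ is finitely presented, and the claim follows.

{\bf Claim 2:} If $x$ has height $n\geq10$, then the subcomplex $\cX_{<x}$ spanned by the vertices below $x$ is connected and simply connected.

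We may assume that $x=[\{U_1,\dots,U_n\},1]$. A vertex below $x$ is a class $[\cP,u]$ with $\cP$ strictly coarser and with $u$ taking a constant value $l_i$ on each $U_i$. It is determined by $\cP$ and by the \emph{ratios} $l_il_j^{-1}$, for $U_i,U_j$ in a common piece of $\cP$. Call \emph{fusion} such a vertex of height $n-1$: it merges two sets $U_i,U_j$ with a given ratio. A vertex is below or equal to a fusion exactly when it merges the same two sets with the same ratio.

The cones $\cX_{\leq m}$, where $m$ is a fusion, cover $\cX_{<x}$. If finitely many fusions have a common lower bound, then they have a greatest one. It is obtained by merging along the connected components of the graph formed by their pairs $\{i,j\}$, the ratios being forced along paths. Thus all nonempty finite intersections of our cones are cones. By the nerve theorem \cite{Bjo95}, $\cX_{<x}$ is homotopy equivalent to the complex whose simplices are the finite sets of fusions with a common lower bound.

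Four fusions involve at most eight of the sets $U_i$. A fusion $m$ of two other sets can be added to any simplex spanned by some of these four. Hence any subcomplex with at most four vertices lies in the star of a vertex. It follows that the nerve is connected, that each edge path of length three is homotopic relative to its endpoints to one of length two, and that loops of length at most three are contractible. This proves the claim.

The complex $\cX_n$ is obtained from $\cX_{n-1}$ by coning off the complexes $\cX_{<x}$ for $x$ of height $n$. For $n\geq10$ this changes neither $\pi_0$ nor $\pi_1$. As $\cX$ is contractible, $\cX_9$ is connected and simply connected. The stabiliser of a simplex fixes it pointwise since heights are preserved. We conclude by Claim 1 and Theorem \ref{th:finiteness}(5).
\end{proof}

\subsection{Classification of cocycles}

Let $M$ be a group. A \emph{cocycle} is a map $c:W\times Y\to M$ such that each $c(w,\cdot)$ is locally constant and
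$$c(w_1w_2,y)=c(w_1,w_2y)\,c(w_2,y).$$
We show that every cocycle is cohomologous to a morphism. Results of this kind for shifts are due to Chung and Jiang \cite{CJ17}, among others, and are used in \cite{BT26}. The idea of passing from a subgroup to the elements commuting with it goes back to Popa \cite{Pop07}.

\begin{lemma}\label{lem:partition}
The following assertions hold.
\begin{enumerate}
\item If a subgroup $A\leq G$ permutes the pieces of a clopen partition of $Y$, then the piece containing $y$ depends only on the coordinates $y(z)$ for which $Az$ is finite.
\item A clopen partition of $Y$ whose pieces are permuted by $\ov\La$ has only one piece. The same holds for $\La$ acting on $\fC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (1). By compactness the partition depends on finitely many coordinates. Let $I$ be the set of $z$ such that two points differing only at $z$ can lie in different pieces. Then $I$ is finite and $A$-invariant. Changing one coordinate at a time shows that the partition depends only on the coordinates in $I$.

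Proof of (2). The partition is finite, so there is $\la\in\La$ of infinite order such that $\ov\la$ preserves each piece. Each piece is open, so it contains a point with no coordinate equal to $\la^-$. Each piece is closed, so by (M3) it contains the point with all coordinates equal to $\la^+$. Hence there is only one piece. The argument for $\fC$ is the same.
\end{proof}

\begin{proposition}\label{prop:cocycle}
For every cocycle $c:W\times Y\to M$ there are a locally constant map $b:Y\to M$ and a morphism $\rho:W\to M$ such that
$$b(wy)\,c(w,y)\,b(y)^{-1}=\rho(w)\quad\text{for all }w\in W,\ y\in Y.$$
\end{proposition}

\begin{proof}
We first make $c$ constant on the subgroup $A$ given by property (C). We then treat $G\times\ov{\La^\pm}$, and finally the coordinate groups $\La_z$.

{\bf The subgroup $A$.}
For $a$ in a finite symmetric generating set of $A$, the maps $c(a,\cdot)$ depend on finitely many coordinates. Let $\Omega$ be the union of the $A$-orbits of these coordinates. By the cocycle identity, every $c(a,\cdot)$ with $a\in A$ depends only on the coordinates in $\Omega$. Choose $g\in G$ centralising $A$ with $g\Omega\cap\Omega=\emptyset$.

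Fix a point $o\in Y$ whose coordinates are all equal. Let $q(y)$ be the point that agrees with $y$ on $\Omega$ and with $o$ elsewhere. The map $q$ is continuous and commutes with $A$. For $a\in A$ we have $c(a,q(y))=c(a,y)$, and $c(a,gq(y))=c(a,o)$ because $gq(y)$ agrees with $o$ on $\Omega$. Put $b(y):=c(g,q(y))$. Expanding both sides of $c(ag,q(y))=c(ga,q(y))$ gives
$$c(a,o)\,b(y)=b(ay)\,c(a,y).$$
We replace $c$ by the cocycle $b(wy)c(w,y)b(y)^{-1}$. Now $c(a,\cdot)$ is constant for all $a\in A$.

Let $W_1$ be the subgroup of those $w\in W$ for which $c(w,\cdot)$ is constant, and write $\rho(w)$ for its value. The map $\rho$ is a morphism on $W_1$, so it remains to show that $W_1=W$.

{\bf The subgroup $G\times\ov{\La^\pm}$.}
If $a\in W_1$ commutes with $w\in W$, then $c(w,ay)=\rho(a)c(w,y)\rho(a)^{-1}$. Hence $a$ permutes the level sets of $c(w,\cdot)$. The group $\ov{\La^\pm}$ commutes with $A$, which has no finite orbit, so $\ov{\La^\pm}\subset W_1$ by Lemma \ref{lem:partition}(1). The group $G$ commutes with $\ov\La$, so $G\subset W_1$ by Lemma \ref{lem:partition}(2).

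{\bf The coordinate groups.}
Fix $z\in Z$. For $\la\in\La$, the element $\la_z$ commutes with $\Stab_G(z)$, whose only finite orbit is $\{z\}$. By Lemma \ref{lem:partition}(1) we can write $c(\la_z,y)=f(\la,y(z))$ for a map $f:\La\times\fC\to M$ that is locally constant in the second variable.

Put $\la^z:=\la_z^{-1}\ov\la$. This element acts by $\la$ on all coordinates except $z$, which it leaves unchanged. From $\ov\la=\la_z\la^z$ we get
$$c(\la^z,y)=f(\la,y(z))^{-1}\rho(\ov\la).$$
The right-hand side depends only on $y(z)$, and $\la\mapsto\la^z$ is a morphism. So the cocycle identity shows that, for each $x\in\fC$, the map $\la\mapsto f(\la,x)^{-1}\rho(\ov\la)$ is a morphism. It is determined by its values on two generators of $\La$. Therefore the whole function $f(\cdot,x)$ is locally constant in $x$, and the level sets of $x\mapsto f(\cdot,x)$ form a clopen partition of $\fC$.

For $\la,\kappa\in\La$ we have $f(\la,\kappa x)=f(\la\kappa,x)f(\kappa,x)^{-1}$, so $\La$ permutes these level sets. By Lemma \ref{lem:partition}(2) there is only one. Hence $\La_z\subset W_1$ for all $z$, and $W_1=W$.
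\end{proof}

\subsection{Decomposition of automorphisms}

Write $\wh W$ and $\wh S$ for the normalisers of $W$ and $S$ in $\Homeo(Y)$. In this subsection the hat refers to $\Homeo(Y)$ for these two groups only. As in \cite{Bro20}, the first step is to show that automorphisms are spatial.

\begin{proposition}\label{prop:spatial}
We have $\wh W=W(\La,\La^\pm,\wh G)$. In particular, $\wh W/W\simeq\wh G/G$.
\end{proposition}

\begin{proof}
The right-hand side normalises $W$. For the converse, put $K:=\oplus_Z\La$.

{\bf Claim 1:} The centraliser of $K$ in $\Homeo(Y)$ is trivial.

Let $z\in Z$ and let $O\subset\fC$ be clopen. Consider the elements $\la\in\La$ of infinite order with $\la^+,\la^-\in O$. By (M3), the union of the fixed sets of the corresponding $\la_z$ is dense in $\{y:\ y(z)\in O\}$. A homeomorphism centralising $K$ therefore preserves all sets of this form, and is the identity.

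Now fix $\eta\in\wh W$.

{\bf Claim 2:} For each $z\in Z$ there is $z'\in Z$ with $\eta\La_z\eta^{-1}\subset\La_{z'}$.

The group $K':=\eta K\eta^{-1}$ is normal in $W$. The intersection $K\cap K'$ contains $[K,K']$, which is nontrivial by Claim 1. Taking commutators with a suitable coordinate group shows that $K'\cap\La_p$ is nontrivial for some $p\in Z$. Since $G$ is transitive, there is a nontrivial normal subgroup $\Delta\lhd\La$ with $\Delta_p\subset K'$ for all $p$. Each $\Delta_p$ normalises $B:=\eta\La_z\eta^{-1}$, because $B$ is normal in $K'$.

We have $B\simeq\La$. So by (M2) there is $z'$ such that $B\cap\La_p$ is trivial for all $p\neq z'$. If $k\in B\cap K$ and $k(p)\neq1$, then by (M2) some commutator $[k,\delta_p]$ with $\delta\in\Delta$ is a nontrivial element of $B\cap\La_p$. Hence $B\cap K\subset\La_{z'}$.

Let $fg\in B$, with $f\in(\La^\pm)^Z$ and $g\in G$, and let $p\neq z'$. For all $\delta\in\Delta$, the commutator
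$$[fg,\delta_p]=\big(f(gp)\,\delta\,f(gp)^{-1}\big)_{gp}\cdot\delta_p^{-1}$$
lies in $B\cap K$, so it is trivial at $p$. This forces $gp=p$, and $f(p)$ centralises $\Delta$, so $f(p)=1$. As this holds for all $p\neq z'$, we get $fg\in\La_{z'}$. The claim is proved.

Applying Claim 2 to $\eta^{-1}$ as well, we obtain a permutation $\sigma$ of $Z$ with $\eta\La_z\eta^{-1}=\La_{\sigma z}$ for all $z$. The permutations that $W$ induces on the family $(\La_z)_{z\in Z}$ form the group $G$, so $\sigma\in\wh G$. After replacing $\eta$ by $\sigma^{-1}\eta$, we may assume that $\eta$ normalises each $\La_z$. By (M1) it acts on $K$ in the same way as some $f\in(\La^\pm)^Z$, and $\eta=f$ by Claim 1. Since $G$ has property (E), Lemma \ref{lem:maps} gives $f\in K\cdot\ov{\La^\pm}\subset W$.
\end{proof}

\begin{proposition}\label{prop:out}
We have $\wh S=S\cdot\wh W$ and $S\cap\wh W=W$. Consequently, $\Out(S)\simeq\wh G/G$.
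\end{proposition}

\begin{proof}
Clearly $\wh W\subset\wh S$.

{\bf Claim:} Let $d:Y\to W$ be locally constant and put $\zeta(y):=d(y)y$. If there is a map $\tau:W\to W$ with $\zeta(wy)=\tau(w)\zeta(y)$ for all $w$ and $y$, then $\zeta\in W$.

By topological freeness we have $d(wy)w=\tau(w)d(y)$. So $W$ permutes the level sets of $d$, and $d$ is constant by Lemma \ref{lem:partition}(2). This proves the claim, and with it the equality $S\cap\wh W=W$.

Let $\theta\in\wh S$. For $w\in W$ we have $\theta w\theta^{-1}\in S$. The formula
$$c(w,y):=(\theta w\theta^{-1})'(\theta y)$$
defines a cocycle with values in $W$, and $\theta(wy)=c(w,y)\theta(y)$. Take $b$ and $\rho$ from Proposition \ref{prop:cocycle} and put $\eta(y):=b(y)\theta(y)$. The map $\eta$ is continuous and satisfies $\eta(wy)=\rho(w)\eta(y)$. Starting from $\theta^{-1}$, we obtain $\tilde b$, $\tilde\rho$ and $\tilde\eta$ in the same way. We have
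$$\tilde\eta\eta(y)=\tilde\rho(b(y))\,\tilde b(\theta y)\,y,\qquad\tilde\eta\eta(wy)=\tilde\rho(\rho(w))\,\tilde\eta\eta(y).$$
By the claim, $\tilde\eta\eta\in W$, and likewise $\eta\tilde\eta\in W$. Thus $\eta$ and $\tilde\eta$ are homeomorphisms and $\eta^{-1}\in W\tilde\eta$. Both conjugate $W$ into itself, so $\eta\in\wh W$. The homeomorphism $\eta\theta^{-1}:y\mapsto b(\theta^{-1}y)y$ belongs to $S$. Hence $\theta\in S\cdot\wh W$.

By Rubin's theorem and Proposition \ref{prop:spatial},
$$\Out(S)\simeq\wh S/S\simeq\wh W/W\simeq\wh G/G.\qedhere$$
\end{proof}

\subsection{Proofs of the main results}\label{sec:conclusion}

\begin{theorem}\label{th:simple}
Every admissible group $G$ embeds in a finitely presented infinite simple group $S$ with $\Out(S)\simeq\wh G/G$.
\end{theorem}

\begin{proof}
The group $G^+$ of Lemma \ref{lem:plus} contains $G$, is admissible, has properties (E) and (C), and has the same normaliser quotient. The full group $S$ built from $G^+$ contains $G^+$. It has the required properties by Propositions \ref{prop:simple}, \ref{prop:fp} and \ref{prop:out}.
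\end{proof}

\begin{theorem}\label{th:main}
The following conditions on a group $Q$ are equivalent.
\begin{enumerate}
\item $Q$ is countable and recursively presented.
\item $Q\simeq\Out(S)$ for a finitely presented group $S$.
\item $Q\simeq\Out(S)$ for a finitely presented infinite simple group $S$.
\end{enumerate}
In \textup{(3)}, $S$ can be chosen to contain any given permutation group of type \textup{(A)}, and in particular any given hyperbolic group.
\end{theorem}

\begin{proof}
Condition (3) implies (2), which implies (1) by Lemma \ref{lem:necessary}. Assume (1), and let $J$ have type (A). Theorem \ref{th:permutation} gives an admissible group $G$ containing $J$ with $\wh G/G\simeq Q$. Theorem \ref{th:simple} then gives $S$.
\end{proof}

\begin{example}
The group $H$ of Lemma \ref{lem:H} has property (C), with $A=T\times1$. Since it also has property (E) and $\wh H=H$, the topological full group of
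$$\oplus_{\Q_2\times\Q_2}\mathrm{PSL}_2(\Z)\rtimes\big(H\times\mathrm{PGL}_2(\Z)\big)$$
on $\fC^{\Q_2\times\Q_2}$ is an explicit finitely presented simple group all of whose automorphisms are inner.
\end{example}

\end{document}
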